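# Finiteness theorems for the $p$-Laplace operator on Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper studies three questions on the operator $\Delta_pu=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$ on a Riemannian manifold of dimension $n\ge2$:

- How many $p$-harmonic functions of given growth are there?
- How many eigenvalues are there?
- Can an eigenfunction vanish on an open set?

We address all three for $p>n$. The common tool is a Hardy inequality for the linearized $p$-Laplacian, which we derive from the $p$-Bochner formula of [Va].

### 1.1 $p$-harmonic functions of polynomial growth

Let $M$ be complete with $\operatorname{Ric}\ge0$, and let $\rho$ be the distance from a point $o$. Denote by $\mathcal H_{p,d}$ the set of $p$-harmonic functions on $M$ with $|u|=O((1+\rho)^d)$. In the linear case, Yau's conjecture on the size of this space was settled by T. Colding and W. Minicozzi.

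**Theorem 1.1** (see [CM1, CM2] and [Li]). *For $d\ge1$, $\dim\mathcal H_{2,d}\le C(n)d^{n-1}$.*

For $p\ne2$, the gradient estimate in [WZ] shows that $\mathcal H_{p,d}$ consists of constants when $d<1$. In the Euclidean plane the hodograph method is available [IM]. We are not aware of any dimension bound for large $d$ and $n\ge3$, even on $\mathbb R^n$.

Since $\mathcal H_{p,d}$ is not a vector space, we regard it as a subset of the Banach space $X_d$ of continuous functions with finite norm $\sup_M|u|(1+\rho)^{-2d}$.

**Theorem 1.2.** *Let $M$ be complete with $\operatorname{Ric}\ge0$, and let $p>n$ and $d\ge1$.*

1. *For every $\Lambda$, the $p$-harmonic functions with $|u|\le\Lambda(1+\rho)^d$ form a compact subset of $X_d$ of upper Minkowski dimension at most $C(n,p)d^{n-1}$.*
2. *There is a bounded linear map $X_d\to\mathbb R^N$, with $N\le C(n,p)d^{n-1}$, which is injective on $\mathcal H_{p,d}$.*

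There is also a sharp local statement. Although $p$-harmonic functions are in general only $C^{1,\alpha}$, their metric entropy has the same order as that of harmonic functions.

**Theorem 1.3.** *Let $M$ be complete with $\operatorname{Ric}\ge-(n-1)R^{-2}$, and let $p>n$. Let $\mathcal N(\epsilon)$ be the least number of sets of diameter $\epsilon$ in $C(B_{R/4})$ which cover the restrictions of the $p$-harmonic functions $u:B_R\to[-1,1]$. Then*
$$\log\mathcal N(\epsilon)\le C(n,p)\log^n(1/\epsilon)\qquad\text{for }\epsilon\le1/2 .$$
*In $\mathbb R^n$, $\log\mathcal N(\epsilon)\ge c(n,p)\log^n(1/\epsilon)$ for small $\epsilon$.*

### 1.2 Eigenvalues and unique continuation

Let now $M$ be closed and connected, and consider
$$\Delta_pu=-\lambda|u|^{p-2}u .\tag{1.1}$$
Sharp lower bounds for the first positive eigenvalue are known [Va, NV], and minimax methods give an unbounded sequence of eigenvalues. The problem of describing the whole spectrum goes back at least to [FNSS]. In related settings, P. Binding and B. Rynne [BR] and V. Bobkov [Bo] showed that the minimax sequence can miss eigenvalues. The second paper records discreteness, and even countability, as open problems.

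Unique continuation for $\Delta_p$, which is raised in [Va] in connection with Almgren's frequency, is also open for $n\ge3$. We refer to [GM], and to [Me, Zh] for recent work in the plane and under axial symmetry.

For $p=2$, K. Uhlenbeck [Uh] proved that a generic metric has simple spectrum. We prove a nonlinear version of this theorem. Discreteness and unique continuation, which hold for every metric in the linear case, are now part of the conclusion.

Fix a smooth metric $g$. Let $T_1,T_2,\dots$ be smooth symmetric $2$-tensors with the following property: for every open set $W$, a locally integrable symmetric tensor field on $W$ vanishes if it is orthogonal to all the $T_i$ supported in $W$. Choose $\epsilon_i>0$ so that $\sum\epsilon_i|T_i|_g\le1/2$ and $\sum\epsilon_i\|T_i\|_{C^k}<\infty$ for all $k$. Set
$$g_s=g+\sum_is_iT_i,\qquad s\in\mathcal S=\prod_i[-\epsilon_i,\epsilon_i],$$
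and give $\mathcal S$ the product of the uniform probability measures.

**Theorem 1.4.** *Let $M$ be closed and connected, and let $p>n$. For almost every $s\in\mathcal S$, the $p$-Laplacian of $g_s$ has the following properties.*

1. *Every bounded interval contains only finitely many eigenvalues.*
2. *Two eigenfunctions with the same eigenvalue are proportional.*
3. *The critical set and the nodal set of every nonconstant eigenfunction have measure zero. In particular, no eigenfunction vanishes on a nonempty open set.*

*Consequently, metrics with these properties are dense in the $C^\infty$ topology.*

### 1.3 Techniques and limitations

The difference of two solutions solves a linear equation with a weight comparable to $|\nabla u|^{p-2}+|\nabla v|^{p-2}$. If $u$ is positive and $-\Delta_pu>0$, such weights are controlled by the estimates of L. Damascelli and B. Sciunzi [DS], and a spectral theory for the linearization is available [CES]. For $p$-harmonic functions, or along the nodal set of an eigenfunction, the weight might vanish on an open set. The usual weighted inequalities are then out of reach.

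Our starting point is that, for $p>n$, the function $\log|\nabla u|$ is a strict subsolution of the linearized operator. Pointwise inequalities of this kind are well known, see for example [Sa]. What we add is the resulting Hardy inequality, which gives compactness for differences of solutions without any information on their critical sets.

Two other ideas are borrowed. The iteration of coverings in Section 3 comes from the theory of attractors [EMZ]. The local coordinates in Section 4 are a variant of Minty's parametrization [Mi].

The assumption $p>n$ is essential to the method, and we prove nothing for $p\le n$. We do not settle unique continuation for $p$-harmonic functions, or for the eigenfunctions of a prescribed metric. We also do not prove a lower bound matching Theorem 1.2.

As in [Va], we treat the simpler situation first. Sections 2 and 3 deal with $p$-harmonic functions, and Section 4 adapts the estimates to (1.1).

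## 2. Technical tools

**Notation.** Throughout, $p>n\ge2$. We write $a(\xi)=|\xi|^{p-2}\xi$, both for vectors and for real numbers, and
$$G_u=|\nabla u|^{(p-2)/2}.$$
We use freely the elementary inequalities
$$\begin{gathered}\langle a(\xi)-a(\eta),\xi-\eta\rangle\ge c(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2,\\ |a(\xi)-a(\eta)|\le C(|\xi|+|\eta|)^{p-2}|\xi-\eta|,\end{gathered}\tag{2.1}$$
in which $(|\xi|+|\eta|)^{p-2}$ is comparable to $|\eta|^{p-2}+|\xi-\eta|^{p-2}$.

**Regularity.** Solutions of (1.1), including the case $\lambda=0$, satisfy local $C^{1,\alpha}$ estimates [To]. Since $p>2$, Schauder theory shows that they are $C^3$ on the open set
$$\Omega_u=\{\nabla u\ne0\}.$$

### 2.1 Linearized $p$-Laplacian and $p$-Bochner formula

On $\Omega_u$ set
$$h=\log|\nabla u|,\qquad\nu=\frac{\nabla u}{|\nabla u|},\qquad A=I+(p-2)\,\nu\otimes\nu .$$
The linearized $p$-Laplacian is $P_u\eta=\operatorname{div}(G_u^2A\nabla\eta)$. We split $\nabla h=h_\nu\nu+\nabla^Th$, and we denote by $II$ the second fundamental form of the level sets of $u$.

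The next lemma is a form of the $p$-Bochner formula of [Va, Section 3.1]. We include the computation.

**Lemma 2.1.** *Let $\mathcal B=(p-2)|\nabla^Th|^2+|II|^2-(p-1)h_\nu^2$. On $\Omega_u$,*
$$P_uh=G_u^2\big(\mathcal B+\operatorname{Ric}(\nu,\nu)\big)+\frac{\langle\nabla\Delta_pu,\nabla u\rangle}{|\nabla u|^2}.\tag{2.2}$$
*Moreover, with $c_0=\min\{p-2,\ (p-1)(p-n)/(n-1)\}>0$,*
$$\mathcal B\ge c_0|\nabla h|^2-C|\nabla h|\,|\Delta_pu|\,|\nabla u|^{1-p}.\tag{2.3}$$

*Proof.* Apply the commutation rule
$$\operatorname{div}(\nabla_YX)=Y(\operatorname{div}X)+\operatorname{tr}(\nabla X\circ\nabla Y)+\operatorname{Ric}(X,Y)$$
to $X=a(\nabla u)$ and $Y=\nabla u$. If $H$ is the Hessian of $u$, then $\nabla X=G_u^2AH$, and we get
$$P_u\big(\tfrac12|\nabla u|^2\big)=\langle\nabla\Delta_pu,\nabla u\rangle+G_u^2\operatorname{tr}(AH^2)+|\nabla u|^p\operatorname{Ric}(\nu,\nu).$$
We have $H\nu=|\nabla u|\nabla h$, and $H=|\nabla u|\,II$ on $\nu^\perp$. Hence
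$$\operatorname{tr}(AH^2)=|\nabla u|^2\big((p-1)h_\nu^2+p|\nabla^Th|^2+|II|^2\big).$$
On the other hand,
$$P_u\big(\tfrac12e^{2h}\big)=|\nabla u|^2\Big(P_uh+2G_u^2\big((p-1)h_\nu^2+|\nabla^Th|^2\big)\Big).$$
This proves (2.2). Inequality (2.3) follows from $|II|^2\ge(\operatorname{tr}II)^2/(n-1)$ and
$$\operatorname{tr}II=|\nabla u|^{1-p}\Delta_pu-(p-1)h_\nu .\qquad\square$$

**Remark 2.2.** For the radial $p$-harmonic function on $\mathbb R^n\setminus\{0\}$, the quantity $\mathcal B$ has the sign of $p-n$. Thus the range of $p$ in the lemma cannot be enlarged.

### 2.2 The Hardy inequality

**Proposition 2.3.** *Let $u$ be $p$-harmonic in an open set on which $\operatorname{Ric}\ge-k$, with $k\ge0$. Then $G_u\in W^{1,2}_{\rm loc}$, and for every Lipschitz function $\phi$ with compact support*
$$\int|\nabla(G_u\phi)|^2\le C(n,p)\int G_u^2\big(|\nabla\phi|^2+k\phi^2\big).$$

*Proof.* Let $\chi:\mathbb R\to[0,1]$ be Lipschitz, nondecreasing and zero near $-\infty$. Then $\chi(h)\phi^2$ has compact support in $\Omega_u$. Multiply (2.2) by this function and integrate by parts. The term containing $\chi'$ has a favorable sign, so by (2.3)
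$$c_0\int G_u^2|\nabla h|^2\chi\phi^2\le2(p-1)\int G_u^2\chi\,|\phi||\nabla h||\nabla\phi|+k\int G_u^2\phi^2 .$$
Use Young's inequality and let $\chi\uparrow1$. Since $\nabla G_u=\frac{p-2}2G_u\nabla h$ on $\Omega_u$, we get the desired bound for $\int_{\Omega_u}|\nabla G_u|^2\phi^2$.

Finally, $G_u$ is the uniform limit of the locally Lipschitz functions $(G_u-\epsilon)^+$. Hence it belongs to $W^{1,2}_{\rm loc}$, with zero gradient almost everywhere outside $\Omega_u$. $\square$

## 3. $p$-harmonic functions of polynomial growth

In this section $M$ is complete, $\operatorname{Ric}\ge-(n-1)R^{-2}$, and $B_r$ is the ball of radius $r$ centered at $o$. Constants depend only on $n$ and $p$ unless otherwise stated.

We recall three standard facts. By the Bishop–Gromov theorem, the volume is doubling at scales up to $R$. Moreover, for $x\in B_R$, $0<t\le R$ and $R/2\le r\le R$,
$$|B_t(x)|\ge c(t/R)^n|B_R|,\qquad|B_r\setminus B_{r-t}|\le C(t/R)|B_R| .\tag{3.1}$$
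On a ball $B$ of radius $t\le R$, with $f_B$ the mean value of $f$, we have Buser's inequality (see [Bu, HK])
$$\int_B|f-f_B|^q\le Ct^q\int_B|\nabla f|^q,\qquad q=2,p.\tag{3.2}$$
Since $p>n$, these imply Morrey's inequality [HK]
$$\sup_{B_{R/2}}|f|^p\le\frac C{|B_R|}\int_{B_{3R/4}}\big(|f|^p+R^p|\nabla f|^p\big).\tag{3.3}$$

### 3.1 Differences of solutions

We measure the distance between $u$ and $v$ by the nonsymmetric quantity
$$\mathcal D_R(u,v)=\frac1{|B_R|}\int_{B_R}\big(R^{p-2}G_v^2|u-v|^2+|u-v|^p\big).$$

**Lemma 3.1.** *Let $u$ and $v$ be $p$-harmonic in $B_R$, and set $w=u-v$. If $0\le\eta\le1$ is Lipschitz with compact support in $B_R$, then*
$$\int_{\{\eta=1\}}\big(|\nabla(G_vw)|^2+|\nabla w|^p\big)\le C\int_{B_R}\Big(G_v^2w^2\big(|\nabla\eta|^2+R^{-2}\big)+|w|^p|\nabla\eta|^p\Big).$$
*In particular,*
$$\sup_{B_{R/2}}|u-v|^p\le C\,\mathcal D_R(u,v).\tag{3.4}$$

*Proof.* Test the difference of the two equations with $\eta^pw$. By (2.1) and Young's inequality,
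$$\int\eta^p\big(G_v^2|\nabla w|^2+|\nabla w|^p\big)\le C\int\big(G_v^2w^2|\nabla\eta|^2+|w|^p|\nabla\eta|^p\big).$$
Now apply Proposition 2.3 to $v$, with $\phi=\eta^{p/2}w$. The last statement follows from (3.3). $\square$

### 3.2 The covering estimate

**Proposition 3.2.** *Let $v$ be $p$-harmonic in $B_R$. Let $\mathcal F$ be a family of $p$-harmonic functions in $B_R$ with $\mathcal D_R(u,v)\le\tau$ for all $u\in\mathcal F$. For every integer $m\ge1$, $\mathcal F$ is the union of at most $\exp(Cm^n)$ subfamilies $\mathcal F_j$, each containing a function $v_j$ such that*
$$\mathcal D_{R/2}(u,v_j)\le e^{-m}\tau\qquad\text{for all }u\in\mathcal F_j .$$

*Proof.* After rescaling the metric we can assume that $R=1$. We normalize the measure so that $|B_1|=1$. Set $\ell=1/(2m)$, and for $1/2\le r\le1$ define
$$\delta_r=\ell+r-\rho,\qquad\mathcal E_r(u,v)=\int_{B_r}\left(\frac{G_v^2|u-v|^2}{\delta_r^2}+\frac{|u-v|^p}{\delta_r^p}\right).$$
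Then $\mathcal E_1\le(2m)^p\mathcal D_1$ and $\mathcal D_{1/2}\le C\mathcal E_{1/2}$. We go from $r=1$ to $r=1/2$ in $m$ steps of length $\ell$, using the following claim.

*Claim.* Let $0<\epsilon\le1/4$. A family on which $\mathcal E_r(\cdot,v)\le\tau$ can be split into at most $\exp(C_\epsilon m^{n-1})$ classes such that
$$\mathcal E_{r-\ell}(u,u')\le C\epsilon^2\tau$$
whenever $u$ and $u'$ are in the same class. Here $C$ does not depend on $\epsilon$.

The claim implies the proposition. At each step we take an element of each class as its new center, and we fix $\epsilon=\epsilon(n,p)$ so small that $C(2m)^p(C\epsilon^2)^m\le e^{-m}$ for all $m$.

*Step 1: gradient bound.* Choose $\eta$ equal to $1$ on $B_{r-\ell/2}$ and to $0$ outside $B_{r-\ell/4}$, with $|\nabla\eta|\le4/\ell$. Then $|\nabla\eta|\le8/\delta_r$. By Lemma 3.1, for every $u$ in the family and $w=u-v$,
$$\int_{B_{r-\ell/2}}\big(|\nabla(G_vw)|^2+|\nabla w|^p\big)\le C\tau .\tag{3.5}$$

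*Step 2: Whitney balls.* By Vitali's lemma we can cover $B_{r-\ell}$ by balls $B^i=B_{\epsilon\delta_i}(x_i)$, where $x_i\in B_{r-\ell}$ and $\delta_i=\delta_r(x_i)$, so that the concentric balls of one fifth the radius are disjoint. The balls $B^i$ lie in $B_{r-\ell/2}$, and $\delta_r$ is comparable to $\delta_i$ on $B^i$. By doubling, their overlap is bounded independently of $\epsilon$.

The balls with $t\le\delta_i<2t$ lie in $B_r\setminus B_{r-3t}$. By (3.1), there are at most $C\epsilon^{-n}t^{1-n}$ of them. Summing over dyadic $t\ge2\ell$, the total number of balls is
$$N\le C\epsilon^{-n}m^{n-1}.$$

*Step 3: the classes.* To each $u$ we associate two vectors in $\mathbb R^N$,
$$\Big(|B^i|^{1/2}\delta_i^{-1}(G_vw)_{B^i}\Big)_i\qquad\text{and}\qquad\Big(|B^i|^{1/p}\delta_i^{-1}w_{B^i}\Big)_i .$$
The first has $\ell^2$ norm at most $C\tau^{1/2}$, and the second has $\ell^p$ norm at most $C\tau^{1/p}$. By the usual volume argument we can split the family into at most $(C/\epsilon)^{2N}$ classes, on each of which these vectors vary by at most $\epsilon\tau^{1/2}$ and $\epsilon\tau^{1/p}$ respectively. If $u$ and $u'$ are in the same class, (3.2) and (3.5) give
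$$\int_{B_{r-\ell}}\frac{G_v^2|u-u'|^2}{\delta_r^2}\le C\epsilon^2\tau,\qquad\int_{B_{r-\ell}}\frac{|u-u'|^p}{\delta_r^p}\le C\epsilon^p\tau .$$

*Step 4: change of center.* We have $G_{u'}^2\le CG_v^2+C|\nabla(u'-v)|^{p-2}$. By Hölder's inequality and (3.5),
$$\int_{B_{r-\ell}}|\nabla(u'-v)|^{p-2}\frac{|u-u'|^2}{\delta_r^2}\le(C\tau)^{1-2/p}(C\epsilon^p\tau)^{2/p}=C\epsilon^2\tau .$$
Since $\delta_{r-\ell}\ge\delta_r/2$ on $B_{r-\ell}$, the claim follows. $\square$

### 3.3 Proof of Theorems 1.2 and 1.3

*Proof of Theorem 1.2.* Let $\mathcal F_\Lambda$ be the set in statement 1. It is closed in $X_d$. Fix an integer $k\ge1$, and let $C'$ denote constants which may also depend on $\Lambda$ and $d$. For $R=2^{2k+1}$ and $u\in\mathcal F_\Lambda$ we have $\mathcal D_R(u,0)\le C'2^{2kpd}$.

Apply Proposition 3.2 $k$ times, with $m=\lceil3pd\rceil$. We obtain at most $\exp(Ckd^n)$ subfamilies, on each of which
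$$\mathcal D_{2^{k+1}}(u,v_j)\le C'2^{-kpd}.$$
By (3.4), $|u-v_j|\le C'2^{-kd}$ on $B_{2^k}$. Outside this ball, $|u-v_j|(1+\rho)^{-2d}\le2\Lambda2^{-kd}$. Thus $\mathcal F_\Lambda$ is covered by $\exp(Ckd^n)$ balls of $X_d$ of radius $C'2^{-kd}$. Letting $k\to\infty$ proves statement 1.

For statement 2 we use the following form of Mañé's projection theorem [Ro]. If $K$ is a compact subset of a Banach space and $\dim_{\rm Haus}(K-K)<N$, then a prevalent set of bounded linear maps into $\mathbb R^N$ is injective on $K$.

The Hausdorff dimension of $\mathcal F_\Lambda-\mathcal F_\Lambda$ is at most twice the upper Minkowski dimension of $\mathcal F_\Lambda$. A countable intersection of prevalent sets is nonempty, and $\mathcal H_{p,d}$ is the increasing union of the sets $\mathcal F_\Lambda$, $\Lambda\in\mathbb N$. The conclusion follows. $\square$

*Proof of Theorem 1.3.* For the upper bound, apply Proposition 3.2 once, with $v=0$, $\tau=1$ and $m$ of order $\log(1/\epsilon)$. Then use (3.4).

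For the lower bound take $R=1$. Let $\mathcal P_m$ be the space of polynomials of degree at most $m$ with $\Delta P+(p-2)\partial_1^2P=0$. It has dimension at least $cm^{n-1}$, and $\|P\|_{C^2(B_1)}\le C^m\|P\|_{C(B_{1/4})}$.

Suppose that $\|P\|_{C(B_{1/4})}\le\delta$ and that $\beta=C^m\delta$ is small. Let $u_P$ be the $p$-harmonic function in $B_1$ with boundary values $x_1/2+P$, so that $|u_P|\le1$. Writing the equation in nondivergence form, we see that
$$x_1/2+P\pm C\beta^2(1-|x|^2)$$
are respectively a supersolution and a subsolution. Hence $|u_P-x_1/2-P|\le C\beta^2$.

Take $\delta=C_1^{-m}$, with $C_1$ so large that $C\beta^2\le\epsilon:=\delta^{3/2}$. The ball of radius $\delta$ in $\mathcal P_m$ contains at least $(\delta/4\epsilon)^{\dim\mathcal P_m}\ge\exp(cm^n)$ points at mutual distance at least $4\epsilon$. The corresponding functions $u_P$ are at mutual distance at least $2\epsilon$, and $\log(1/\epsilon)$ is proportional to $m$. $\square$

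## 4. Eigenvalues of the $p$-Laplacian

In this section $M$ is closed and connected. The proof of Theorem 1.4 has three parts. We first extend the Hardy inequality to eigenfunctions. We then show that, for almost every metric, all eigenfunctions are nondegenerate. Finally, we show that a set of positive measure on which a nondegenerate eigenfunction vanishes is destroyed by a suitable change of the metric.

**Notation.** Write $\sigma=(\lambda,s)$, with $\sigma_0=\lambda>0$ and $\sigma_i=s_i$ for $i\geq1$. Set
$$F_\sigma(u)=\int_M\big(|\nabla u|^p-\lambda|u|^p\big)\,dV,$$
computed in the metric $g_s$. Let $\mathcal Z$ be the set of pairs $z=(u,\sigma)$ with $u\ne0$ and $F'_\sigma(u)=0$. By homogeneity, $F_\sigma(u)=0$ on $\mathcal Z$.

The metrics $g_s$ are uniformly equivalent and have uniformly bounded curvature, so norms and volumes can be computed with $g$. We call $z$ *normalized* if $\int|u|^p\,dV_g=1$. Normalized pairs with $\lambda$ in a compact subset of $(0,\infty)$ form a compact set for $C^1$ convergence of $u$. Constants are uniform as long as $\lambda$, $1/\lambda$ and $\|u\|_{C^1}$ stay bounded.

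For a Lipschitz function $\phi$ we put
$$m_u(\phi;E)=\int_E\big(G_u^2+|u|^{p-2}\big)\phi^2,\qquad m_u(\phi)=m_u(\phi;M),$$
$$\|\phi\|_u^2=\int_MG_u^2|\nabla\phi|^2+m_u(\phi).$$

### 4.1 The Hardy inequality for eigenfunctions

**Lemma 4.1.** *Let $(u,\sigma)\in\mathcal Z$. For every $\epsilon\in(0,1/2)$, every measurable set $E$ and every Lipschitz function $\phi$,*
$$m_u(\phi;E)\le C\Big(\epsilon^{(p-2)/2}+\epsilon^{-p}\,|E\cap\Omega_u|^{1/n}\Big)\|\phi\|_u^2 .$$

*Proof.* We work in the metric $g_s$. Set $t=|\nabla u|/|u|$ and $\Theta=\min\{t,1\}^2$.

*Step 1: the region $t\ge\epsilon$.* The function $\Theta$ is locally Lipschitz on $\Omega_u$, with
$$\nabla\Theta=2\Theta\,(\nabla h-\nabla u/u)\,1_{\{t<1\}} .$$
The last term in (2.2) equals $-\lambda(p-1)|u|^{p-2}$. Multiply (2.2) by $\chi(h)\Theta\phi^2$, with $\chi$ as in Proposition 2.3, and integrate by parts. This gives
$$\begin{aligned}\int G_u^2\chi\Theta\phi^2\Big(\mathcal B+2\langle A\nabla h,\nabla h\rangle1_{\{t<1\}}\Big)\le{}&C\int G_u^2\chi\Theta\,|\nabla h|\big(\phi^2+|\phi||\nabla\phi|\big)\\&+Cm_u(\phi).\end{aligned}$$
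Where $t<1$, the bracket on the left is at least $|\nabla h|^2$, by the definition of $\mathcal B$. Where $t\ge1$ we have $|\Delta_pu||\nabla u|^{1-p}\le\lambda$, so by (2.3) the bracket is at least $c_0|\nabla h|^2-C|\nabla h|$. Young's inequality and $\chi\uparrow1$ yield
$$\int_{\Omega_u}G_u^2\Theta|\nabla h|^2\phi^2\le C\|\phi\|_u^2 .\tag{4.1}$$
Therefore the function $\psi=G_u\Theta^{1/2}\phi$, extended by zero outside $\Omega_u$, satisfies $\|\psi\|_{W^{1,2}(M)}\le C\|\phi\|_u$. By the Sobolev embedding in $L^{2n/(n-1)}$,
$$m_u\big(\phi;E\cap\{t\ge\epsilon\}\big)\le C\epsilon^{-p}\int_{E\cap\Omega_u}\psi^2\le C\epsilon^{-p}|E\cap\Omega_u|^{1/n}\|\phi\|_u^2 .$$

*Step 2: the region $t\le\epsilon$.* Let $\xi(t)$ be a cutoff equal to $1$ for $t\le\epsilon$ and to $0$ for $t\ge2\epsilon$, with $|\xi'|\le2/\epsilon$. Let $\omega(|u|)\in[0,1]$ be a cutoff vanishing near $u=0$, with $|u||\omega'|\le2$.

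The function $\phi^2\xi\omega/u$ is Lipschitz, and we use it to test (1.1). Since $|\nabla u|^{p-1}/|u|=G_u\,t^{p/2}|u|^{(p-2)/2}$, we obtain
$$\begin{aligned}\lambda\int|u|^{p-2}\phi^2\xi\omega\le{}&C\int_{\{t\le2\epsilon\}}\Big(t^{p/2}\,G_u|\nabla\phi|\,|u|^{\frac{p-2}2}|\phi|+t^p|u|^{p-2}\phi^2\Big)\\&+C\int_{\{\epsilon\le t\le2\epsilon\}}t^{\frac{p-2}2}\Big(G_u\Theta^{1/2}|\nabla h||\phi|\Big)|u|^{\frac{p-2}2}|\phi| .\end{aligned}$$
By (4.1), the right hand side is at most $C\epsilon^{(p-2)/2}\|\phi\|_u^2$. Let $\omega\uparrow1$, and observe that $G_u^2\le|u|^{p-2}$ where $t\le1$.

The integrand of $m_u$ vanishes where $u=|\nabla u|=0$, so the proof is complete. $\square$

Taking $\phi=1$ and $E=M\setminus\Omega_u$, and letting $\epsilon\to0$, we find that
$$|\{\nabla u=0,\ u\ne0\}|=0 .\tag{4.2}$$
The lemma will otherwise be used in the following form. For every $\epsilon>0$ there is $\kappa>0$ such that
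$$|E\cap\Omega_u|\le\kappa\quad\Longrightarrow\quad m_u(\phi;E)\le\epsilon\|\phi\|_u^2 .\tag{4.3}$$

### 4.2 The linearized problem

Let $H_u$ be the Hilbert space obtained by completing the Lipschitz functions with respect to $\|\cdot\|_u$. By (4.2), its elements can be identified with functions in $W^{1,2}_{\rm loc}(\Omega_u)$. By (4.3) and Rellich's theorem on relatively compact subsets of $\Omega_u$, the quadratic form $m_u$ is compact on $H_u$.

For $z=(u,\sigma)\in\mathcal Z$ define
$$Q_z(\phi,\varphi)=F''_\sigma(u)(\phi,\varphi)=p\int\Big(G_u^2\langle A\nabla\phi,\nabla\varphi\rangle-(p-1)\lambda|u|^{p-2}\phi\varphi\Big)dV,$$
$$\ell_{z,i}(\phi)=\partial_{\sigma_i}F'_\sigma(u)\phi,\qquad i\ge0 .$$
These are bounded on $H_u$. The form $Q_z$ is a compact perturbation of a coercive form, so the Fredholm alternative applies to it. Its kernel contains $u$, and $\ell_{z,0}(u)\ne0$.

**Definition 4.2.** We say that $z$ is *nondegenerate* if the kernel of $Q_z$ is $\mathbb Ru$.

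For two functions $u,u'$ set $w=u-u'$ and $N(u,u')^2=\|w\|_u^2+\|w\|_{u'}^2$. Then
$$c\|w\|_{W^{1,p}}^p\le N^2\le C\|w\|^2_{C^1}.$$
If $\Phi$ is $F_\sigma$ or one of the functionals $\partial_{\sigma_i}F_\sigma$, Hölder's inequality and Taylor's formula give
$$|\Phi'(u)\phi|\le C\|\phi\|_u,\qquad|\Phi(u)-\Phi(u')-\Phi'(u')w|\le CN^2 .\tag{4.4}$$
By (2.1), there are constants $c_1,C_1>0$ such that
$$\begin{gathered}\big(F'_\sigma(u)-F'_\sigma(u')\big)w\ge c_1N^2-C_1\big(m_u(w)+m_{u'}(w)\big),\\ Q_z(\phi,\phi)\ge c_1\|\phi\|_u^2-C_1m_u(\phi).\end{gathered}\tag{4.5}$$

**Lemma 4.3.** *Let $z_j,z\in\mathcal Z$, with $u_j\to u$ in $C^1$ and with $\sigma_j-\sigma$ supported in a fixed finite set of indices. Suppose that $0\ne t_j\to0$, that $N(u_j,u)=O(|t_j|)$, and that $(\sigma_j-\sigma)/t_j\to\dot\sigma$. Then a subsequence of $(u_j-u)/t_j$ converges weakly in $H_u$ to a solution $\dot u$ of*
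$$Q_z(\dot u,\cdot)+\sum_i\dot\sigma_i\,\ell_{z,i}=0 .\tag{4.6}$$

*Proof.* The sequence is bounded in $H_u$. For a Lipschitz function $\varphi$,
$$0=\big(F'_{\sigma_j}(u_j)-F'_\sigma(u_j)\big)\varphi+\big(F'_\sigma(u_j)-F'_\sigma(u)\big)\varphi .$$
The first term, divided by $t_j$, tends to $\sum\dot\sigma_i\ell_{z,i}(\varphi)$. For $\alpha=\min\{1,(p-2)/2\}$ we have
$$|a(\xi+\eta)-a(\xi)-Da(\xi)\eta|\le C(|\xi|+|\eta|)^{p-2-\alpha}|\eta|^{1+\alpha}.$$
Hence the second term differs from $Q_z(u_j-u,\varphi)$ by at most $C_\varphi\|u_j-u\|_{C^1}^\alpha N(u_j,u)=o(t_j)$. Lipschitz functions are dense in $H_u$, so (4.6) follows. $\square$

**Lemma 4.4.** *Let $W\subset\Omega_u$ be open and let $\phi\in W^{1,2}_{\rm loc}(W)$. If $\ell_{z,i}(\phi)=0$ for all $i\ge1$ with $\operatorname{supp}T_i\subset W$, then $\phi=0$ almost everywhere in $W$.*

*Proof.* We have $\partial_{s_i}F_\sigma(u)=\int\langle S(u),T_i\rangle\,dV$, where
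$$S(u)=\tfrac12\big(|\nabla u|^p-\lambda|u|^p\big)g_s-\tfrac p2|\nabla u|^{p-2}\,du\otimes du .\tag{4.7}$$
By the choice of the $T_i$, the variation of $S$ in the direction $\phi$ vanishes almost everywhere in $W$. Its restriction to $\nu^\perp$ gives $|\nabla u|^{p-1}\phi_\nu=\lambda a(u)\phi$. Its $(\nu,\nu)$ component then gives $\phi_\nu=0$. Hence $u\phi=0$, and $u\ne0$ almost everywhere in $\Omega_u$. $\square$

### 4.3 Generic nondegeneracy

We give $\mathcal Z$ the following topology:
$$z_j\to z\quad\text{if}\quad u_j\to u\ \text{ in }C^1,\qquad\sigma_j\to\sigma,\qquad|\Omega_{u_j}\triangle\,\Omega_u|\to0 .$$
This makes $\mathcal Z$ a separable metric space. The last condition is needed because we do not yet know that critical sets have measure zero. It follows from the first one whenever $|M\setminus\Omega_u|=0$.

**Remark 4.5.** We will apply Fubini's theorem to several subsets of $\mathcal S$. Each is the projection of a set defined by Borel conditions on a Polish space; an element of $H_u$ can be coded by a Cauchy sequence taken from a fixed countable set of smooth functions. These subsets are therefore analytic, hence measurable [Ke].

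**Lemma 4.6.** *For every $z^0\in\mathcal Z$ and $\epsilon>0$ there are a neighborhood $\mathcal U$ of $z^0$, a finite set $J\subset\{1,2,\dots\}$ and a constant $K$ such that*
$$m_u(\phi)\le\epsilon\|\phi\|_u^2+K\sum_{i\in J}\ell_{z,i}(\phi)^2\qquad\text{for all }z\in\mathcal U,\ \phi\in H_u .$$

*Proof.* Otherwise there are $z_j\to z^0$ and Lipschitz functions $\phi_j$ such that
$$\|\phi_j\|_{u_j}=1,\qquad m_{u_j}(\phi_j)\ge\epsilon,\qquad\ell_{z_j,i}(\phi_j)\to0\ \text{ for every }i\ge1 .$$
A subsequence of $\phi_j$ converges weakly in $W^{1,2}_{\rm loc}(\Omega_{u^0})$. By Lemma 4.4 the limit is zero, so $m_{u_j}(\phi_j;\mathcal C)\to0$ for every compact set $\mathcal C\subset\Omega_{u^0}$.

We can choose $\mathcal C$ so that $|\Omega_{u_j}\setminus\mathcal C|$ is as small as we like for large $j$. Then (4.3) gives $m_{u_j}(\phi_j;M\setminus\mathcal C)\le\epsilon/2$, a contradiction. $\square$

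We apply this lemma with $\epsilon=c_1/(2C_1)$. By (4.5), for $z\in\mathcal U$,
$$Q_z(\phi,\phi)=0\quad\text{and}\quad\ell_{z,i}(\phi)=0\ \text{ for all } i\in J\qquad\Longrightarrow\qquad\phi=0 .\tag{4.8}$$
Let $\bar J=J\cup\{0\}$. Define $y(u)\in\mathbb R^{\bar J}$ by $y_i(u)=\partial_{\sigma_i}F_\sigma(u)|_{\sigma=\sigma^0}$.

**Lemma 4.7.** *After shrinking $\mathcal U$, there are constants $K'$ and $C$ with the following property. Set*
$$\zeta(z)=K'y(u)-\sigma_{\bar J}\in\mathbb R^{\bar J}.$$
*If $z,z'\in\mathcal U$ and $s_i=s'_i$ for all $i\notin J$, then*
$$N(u,u')+|\sigma-\sigma'|\le C\,|\zeta(z)-\zeta(z')| .$$

*Proof.* Let $w=u-u'$ and $N=N(u,u')$. We write $\delta y$, $\delta\sigma$, $\delta\zeta$ for the differences between the values at $z$ and at $z'$. By $o(1)$ we mean a quantity which tends to zero as $\mathcal U$ shrinks to $z^0$.

By (4.4), $|\delta y|\le CN$. Moreover, for $i\in\bar J$, both $\ell_{z,i}(w)$ and $\ell_{z',i}(w)$ are equal to $\delta y_i+o(1)N$. The two equations give
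$$0=\big(F'_\sigma(u)-F'_\sigma(u')\big)w+\big(F'_\sigma(u')-F'_{\sigma'}(u')\big)w .$$
By (4.5) and Lemma 4.6, the first term is at least $\frac{c_1}4N^2-K'|\delta y|^2$ for a suitable $K'$. The second term equals $\delta\sigma\cdot\delta y+o(1)|\delta\sigma|N$. Therefore
$$\tfrac{c_1}4N^2\le\delta y\cdot\delta\zeta+o(1)|\delta\sigma|N .$$
Since $|\delta\sigma|\le|\delta\zeta|+CK'N$, the conclusion follows. $\square$

**Proposition 4.8.** *For almost every $s\in\mathcal S$, all pairs $(u,\lambda,s)\in\mathcal Z$ are nondegenerate.*

*Proof.* Countably many open sets $\mathcal U$ as above cover $\mathcal Z$. Fix one of them, and fix the coordinates $s_i$ with $i\notin J$. Let $E\subset\mathbb R^{\bar J}$ be the image under $\zeta$ of the degenerate pairs in $\mathcal U$ with these coordinates.

By Lemma 4.7, $\sigma_{\bar J}$ and $y_0$ are Lipschitz functions on $E$. Extend them to Lipschitz functions on $\mathbb R^{\bar J}$, and set
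$$\Psi=(s_J,y_0):\mathbb R^{\bar J}\to\mathbb R^{\bar J}.$$
We claim that $\Psi(E)$ has measure zero.

Suppose not. By Rademacher's theorem and the area formula, there is a point $\zeta(z)\in E$ which is a density point of $\overline E$, at which the extensions are differentiable and $D\Psi$ is invertible. For every direction $\dot\zeta$ there are points of $E$ of the form $\zeta(z)+t_j\dot\zeta+o(t_j)$, with $t_j\downarrow0$.

By Lemmas 4.7 and 4.3, equation (4.6) has a solution for $\dot\sigma=D\sigma_{\bar J}\,\dot\zeta$. As $\dot\zeta$ varies, $(\dot\sigma_i)_{i\in J}$ takes all values in $\mathbb R^J$.

Since $z$ is degenerate, the kernel of $Q_z$ contains some $\phi\ne0$ with $\ell_{z,0}(\phi)=0$. Testing (4.6) with $\phi$, we get $\ell_{z,i}(\phi)=0$ for all $i\in J$. This contradicts (4.8) and proves the claim.

If $(u,\sigma)\in\mathcal U$ is degenerate, then so is $(\theta u,\sigma)\in\mathcal U$ for $\theta$ close to $1$, and $y_0(\theta u)=\theta^py_0(u)\ne0$. Thus every nonempty fiber of $\Psi(E)$ over a point $s_J$ contains an interval. It follows that the set of such points $s_J$ has measure zero. Fubini's theorem in the remaining coordinates completes the proof. $\square$

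Nondegenerate pairs satisfy the following stability estimate.

**Lemma 4.9.** *Let $z_j\to z$ be normalized pairs, with $z$ nondegenerate. Suppose that $s_j=s+t_j\dot s$, where $\dot s\neq0$ has finite support. Then, for large $j$,*
$$N(u_j,u)+|\lambda_j-\lambda|\le C|t_j| .$$
*In particular $z_j=z$ if $t_j=0$. Moreover,*
$$(\lambda_j-\lambda)\int|u|^p\,dV_{g_s}=t_j\sum_i\dot s_i\,\partial_{s_i}F_\sigma(u)+o(t_j).\tag{4.9}$$

*Proof.* Set $w_j=u_j-u$ and $N_j=N(u_j,u)$. We have $F_{\sigma_j}(u_j)=0$, while $F_\sigma(u_j)=O(N_j^2)$ by (4.4). Expanding in $\sigma$, we get
$$|\lambda_j-\lambda|\le C\big(|t_j|+N_j^2\big).$$
The same expansion gives (4.9) once we know that $N_j=O(|t_j|)$.

Suppose that $N_j>0$ and $t_j/N_j\to0$ along a subsequence. By Lemma 4.3, $w_j/N_j$ converges weakly to an element $\phi$ of the kernel of $Q_z$. The normalization gives $\int a(u)\phi\,dV_g=0$, so $\phi=0$.

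Using Rellich's theorem and (4.3) as in Lemma 4.6, we obtain
$$m_u(w_j)+m_{u_j}(w_j)=o(N_j^2).$$
On the other hand, (4.5) and the equations give
$$c_1N_j^2\le C_1\big(m_u(w_j)+m_{u_j}(w_j)\big)+C|\sigma_j-\sigma|N_j .$$
The right hand side is $o(N_j^2)$, a contradiction. $\square$

### 4.4 Unique continuation

**Proposition 4.10.** *For almost every $s\in\mathcal S$, all pairs $(u,\lambda,s)\in\mathcal Z$ satisfy $|M\setminus\Omega_u|=0$.*

*Proof.* It is enough to consider normalized nondegenerate pairs with $\Lambda^{-1}<\lambda<\Lambda$, for a fixed $\Lambda$. Call such a pair *bad* if the set
$$\Sigma=\{u=0,\ \nabla u=0\}$$
has positive measure. By (4.2), we have to show that for almost every $s$ there are no bad pairs.

Fix a small $\kappa>0$. By (4.3), we can choose it so that the terms $m_u(\phi)$ can be absorbed in the estimates below whenever $\phi$ vanishes outside a set $E$ with $|E\cap\Omega_u|\le2\kappa$.

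We say that a nonzero rational vector $\dot s$ with finite support is *admissible* for $z$ if there are $\beta>0$, $\dot\lambda\in\mathbb R$ and $\phi\in H_u$ such that:

- **(a)** $2\beta<\max|\nabla u|$ and $|\{0<|\nabla u|<2\beta\}|\le\kappa$;
- **(b)** the tensors $T_i$ with $\dot s_i\ne0$ are supported in $\{|\nabla u|>\beta\}$;
- **(c)** $\phi$ solves (4.6) with $\dot\sigma=(\dot\lambda,\dot s)$;
- **(d)** $\phi>1/2$ on $\{|\nabla u|=\beta\}$, and $|\dot\lambda|\max|u|<\lambda/4$.

By (b) and (c), $\phi$ solves a uniformly elliptic equation near $\{|\nabla u|=\beta\}$. It is therefore continuous there, and (d) makes sense.

*Step 1: every bad pair has an admissible direction.* Choose $\beta$ as in (a). Let $H_0\subset H_u$ be the closure of the Lipschitz functions supported in $\{|\nabla u|<2\beta\}$. By (4.3) and (4.5), $Q_z$ is coercive on $H_0$. Hence there is $\varphi_0\in H_0$ such that $\phi_0=1+\varphi_0$ satisfies $Q_z(\phi_0,\cdot)=0$ on $H_0$.

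Since $Q_z(1,\varphi)\le0$ for $\varphi\ge0$, testing with the negative part of $\varphi_0$ shows that $\varphi_0\ge0$. Thus $\phi_0\ge1$.

Let $W=\{|\nabla u|>3\beta/2\}$. Suppose that $\varphi\in H_u$ is annihilated by all the $\ell_{z,i}$, $i\ge1$, with $\operatorname{supp}T_i\subset W$. By Lemma 4.4, $\varphi$ vanishes on $W$. Multiplying by a cutoff function, we see that $\varphi\in H_0$, so $Q_z(\phi_0,\varphi)=0$.

By the Hahn–Banach theorem, there is a sequence of rational vectors $\dot s$, involving only tensors supported in $W$, such that
$$\sum_{i\ge1}\dot s_i\ell_{z,i}\to-Q_z(\phi_0,\cdot)\qquad\text{in }H_u^* .$$
For each of them choose $\dot\lambda$ so that $\dot\lambda\ell_{z,0}+\sum\dot s_i\ell_{z,i}$ vanishes on $u$. Since $Q_z(\phi_0,u)=0$, we have $\dot\lambda\to0$.

By nondegeneracy and the Fredholm alternative, (4.6) has solutions $\phi$ which converge to $\phi_0$ in $H_u$. Near $\{|\nabla u|=\beta\}$, the difference $\phi-\phi_0$ solves a uniformly elliptic equation with right hand side $O(\dot\lambda)$. So the convergence is uniform on this set, and (d) holds far enough along the sequence.

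*Step 2: bad pairs are isolated along admissible lines.* Let $\dot s$ be admissible for a bad pair $z$. Suppose that $z_j\to z$ are normalized, with $z_j\ne z$ and $s_j=s+t_j\dot s$. By Lemma 4.9, $t_j\ne0$ for large $j$, and we can apply Lemma 4.3.

By nondegeneracy, along a subsequence $(\lambda_j-\lambda)/t_j\to\dot\lambda$, and $(u_j-u)/t_j$ converges weakly to $\phi+bu$ for some $b\in\mathbb R$. Replacing $u_j$ by $(1-bt_j)u_j$, we can assume that $b=0$. We treat the case $t_j>0$; the other case follows by changing the signs of $u$ and $u_j$.

Set $O=\{|\nabla u|<\beta\}$ and $w_j=u_j-u$. The metrics $g_{s_j}$ and $g_s$ agree near $\overline O$. Near $\partial O$, the functions $w_j/t_j$ are bounded in $W^{1,2}$ and solve uniformly elliptic linear equations with bounded coefficients and bounded right hand sides. By the De Giorgi–Nash estimates they converge uniformly to $\phi$ on $\partial O$. Hence $w_j>t_j/2$ on $\partial O$ for large $j$, and
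$$\psi=(t_j/4-w_j)^+\,1_O$$
is a Lipschitz function on $M$.

Let $\theta_j=(\lambda_j/\lambda)^{1/(p-1)}$. Then
$$\lambda_ja(u_j)-\lambda a(u)=c_j\,(\theta_ju_j-u),\qquad0\le c_j\le C\big(|u|^{p-2}+|u_j|^{p-2}\big).$$
By (d), $|(\theta_j-1)u_j|\le t_j/4$ for large $j$. Therefore $\theta_ju_j-u\ge-\psi$ wherever $\psi>0$. Testing the difference of the two equations with $\psi$, we obtain
$$\int\big(G_u^2+G_{u_j}^2\big)|\nabla\psi|^2\le C\big(m_u(\psi)+m_{u_j}(\psi)\big).$$
For large $j$ we have $|O\cap\Omega_{u_j}|\le2\kappa$. By the choice of $\kappa$, the right hand side can be absorbed, and so the left hand side vanishes. Since $|\nabla\psi|\le|\nabla u|+|\nabla u_j|$, the function $\psi$ is constant. It vanishes outside $O$, so it is zero.

We have proved that $w_j\ge t_j/4$ on $O$. In particular, $u_j>0$ on $\Sigma$. By (4.2), almost every point of $\Sigma$ belongs to $\Omega_{u_j}$. Thus
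$$|\Omega_{u_j}\setminus\Omega_u|\ge|\Sigma|>0,$$
which contradicts $z_j\to z$.

*Step 3: conclusion.* Fix $\dot s$ and a line parallel to it. By Step 2, the bad pairs over this line for which $\dot s$ is admissible form a discrete subset of a separable metric space. Hence there are only countably many of them. By Fubini's theorem, the set of parameters $s$ carrying a bad pair with admissible direction $\dot s$ has measure zero. There are countably many directions $\dot s$, so Step 1 completes the proof. $\square$

### 4.5 Proof of Theorem 1.4

Let $\mathcal G\subset\mathcal S$ be a Borel set of full measure on which the conclusions of Propositions 4.8 and 4.10 hold. Fix $s\in\mathcal G$.

*Statement 3* is Proposition 4.10, since the noncritical part of the nodal set is a hypersurface.

*Statement 1.* The eigenvalue $0$ corresponds to the constants, and it is isolated by the Poincaré inequality. Suppose that there are infinitely many normalized eigenfunctions with eigenvalues in $(0,\Lambda]$. Then a sequence of distinct ones converges in $C^1$ to an eigenfunction $u$. Since $|M\setminus\Omega_u|=0$, the convergence also holds in $\mathcal Z$. This contradicts Lemma 4.9 with $t_j=0$.

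*Statement 2.* For $z\in\mathcal Z$ set
$$\mu_i(z)=\frac{\partial_{s_i}F_\sigma(u)}{\int|u|^p\,dV_{g_s}} .$$
Fix $i$ and a line in the $i$-th coordinate direction. Consider the couples $(z,z')$ of normalized pairs over this line which have the same $\sigma$, with $s\in\mathcal G$, and which satisfy $\mu_i(z)\ne\mu_i(z')$.

By Lemma 4.9, and by (4.9) applied to both $z$ and $z'$, each such couple is isolated among them. So they are countably many. By Fubini's theorem, for almost every $s\in\mathcal G$, any two eigenfunctions with the same positive eigenvalue have the same $\mu_i$ for all $i$.

Let $u$ and $u'$ be two such eigenfunctions, scaled so that $\int|u|^p\,dV_{g_s}=\int|u'|^p\,dV_{g_s}$. Then $S(u)=S(u')$. The coefficient of $g_s$ in (4.7) is the largest eigenvalue of $S(u)$, so it is the same for $u$ and $u'$. It follows that $|\nabla u|=|\nabla u'|$ and $|u|=|u'|$ everywhere.

Thus $u'=\pm u$ on each component of $\{u\ne0\}$. The function $\tilde u=(u+u')/2$ satisfies, almost everywhere,
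$$a(\tilde u)=\tfrac12\big(a(u)+a(u')\big),\qquad a(\nabla\tilde u)=\tfrac12\big(a(\nabla u)+a(\nabla u')\big).$$
Hence $\tilde u$ solves (1.1). If both signs occurred, $\tilde u$ would be an eigenfunction vanishing on a nonempty open set, against statement 3. Therefore $u'=u$ or $u'=-u$.

Finally, the metric $g$ is arbitrary and the numbers $\epsilon_i$ can be taken as small as we like. This gives the density statement. $\square$
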